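# The ring of Hecke cycles modulo $p$ and the optimal congruence relation

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $(G,\mathcal X)$ be a Shimura datum of Hodge type and let $p>2$ be a prime at which the level is hyperspecial. Let $M$ be the geometric special fibre of the Shimura variety at a place of norm $q=p^e$, and put $d=\dim M$. The reductions of the Hecke correspondences at $p$ and the Frobenius correspondence are $d$-dimensional cycles on the space $I$ of $p$-power quasi-isogenies between points of $M$. Such cycles form a ring $\mathbb Z[I]$ under composition. Blasius and Rogawski [BR] attached to the datum a polynomial $H$ over the spherical Hecke algebra and predicted that it kills Frobenius on cohomology. The stronger geometric statement is that $H(\mathrm{Frob})=0$ in $\mathbb Q[I]$.

The geometric approach goes back to Faltings and Chai [FC], and was developed by Wedhorn [We] and Moonen [Mo]. Bültel and Wedhorn [BW] proved the relation for $GU(n-1,1)$ with $p$ inert and $n$ even. Koskivirta [Ks] treated odd $n$, Li [Li] spinor groups, and Lee [Le] Hodge type data subject to a Hodge–Newton condition. In cohomology the relation is due to Xiao–Zhu [XZ] and Wu [Wu] for Hodge type, and to Daniels, van Hoften, Kim and Zhang [DHKZ] for abelian type.

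These results each establish one relation. Our aim is to compute the ring in which it holds, and so to find all relations.

In the first part we describe the components of $I$. To a quasi-isogeny $f$ we attach two dominant coweights: the relative position $\nu$ of $f$, and the relative position $\eta$ of $f$ composed with the $p$-Frobenius. This defines strata $I^{\nu,\eta}$. Let $Z_{\nu,\eta}$ be the cycle of the closure of $I^{\nu,\eta}$. We call the elements of $\mathcal Z=\bigoplus\mathbb Z\,Z_{\nu,\eta}$ *Hecke cycles*. Let $\mu$ be the minuscule coweight of the datum and $\sigma$ the Frobenius.

**Theorem.** *The stratum $I^{\nu,\eta}$ is non-empty if and only if $\eta-\nu$ and $\eta-\sigma\nu$ are Weyl conjugates of $\mu$, and then it has pure dimension $d$. If $G^{\rm ad}$ is $\mathbb Q$-simple, $\mathcal Z$ is the group of all $G(\mathbb A_f^p)$-invariant cycles in $\mathbb Z[I]$.*

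In the second part we prove a Satake isomorphism for $\mathcal Z$. Let $(V,r)$ be the representation of the dual group $\hat G$ with highest weight $\mu$, and put $\tau=\sigma^{-1}$.

**Main Theorem.** *The group $\mathcal Z$ is a subring of $\mathbb Z[I]$ containing the Hecke correspondences and $\mathrm{Frob}$. Let $\ell\ne p$ be any prime, and let $\Lambda\ni\sqrt p$ be the ring of integers of a finite extension of $\mathbb Q_\ell$. Then*
$$\mathcal Z\otimes\Lambda\;\cong\;\{\text{conjugation-equivariant morphisms }\hat G\tau\to\mathrm{End}(V)\text{ over }\Lambda\}.$$
*A Hecke correspondence goes to its Satake transform, viewed as a scalar function, and $\mathrm{Frob}$ goes to $x\mapsto q^{d/2}r(x^e)$.*

**Corollary.** *A polynomial over the rational Hecke algebra kills $\mathrm{Frob}$ in $\mathbb Q[I]$ if and only if it is divisible by the squarefree part $H^{\rm red}$ of $H$.*

We also decide when $H=H^{\rm red}$. For $GU(n-1,1)$ it does, so the relation of [BW] generates all others. In that case every Hecke cycle of even multiplicator is a polynomial in $\mathrm{Frob}$ over the rational Hecke algebra. For $GU(a,b)$ with $a>b\geq 2$ and $p$ inert, the Blasius–Rogawski polynomial is never minimal. For a Hilbert modular variety of dimension $g$ with $p$ inert, the minimal degree is $g^2-g+2$ instead of $2^g$.

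Two things are not proved here. We do not describe $\mathcal Z\otimes\mathbb Z_p$ in terms of $\hat G$. And minimality is asserted for cycles, not for their action on cohomology.

The map from functions to cycles is a version of the $S$-operators of Xiao and Zhu [XZ], which adapt those of V. Lafforgue [La]. The deduction of a congruence relation from Cayley–Hamilton also comes from these works. We define the map by the relative traces of Lu and Zheng [LZ]. Its comparison with Hecke correspondences is a cycle version of Wu's theorem $S=T$, and follows his idea of moving the leg to characteristic zero. Bijectivity is proved by computing leading terms along the strata. With $\overline{\mathbb Q}_\ell$-coefficients, its local counterpart is closely related to Zhu's categorical correspondence [Zh2], which we do not use.

Chapter 1 fixes notation and Chapter 2 studies the strata. Chapter 3 collects facts about traces, and Chapter 4 uses them to construct cycles. Chapter 5 identifies the Hecke and Frobenius cycles. Chapter 6 proves the main theorem and its consequences.

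## 1 Notations

**(1.1)** Let $\mathcal G$ be a reductive model of $G$ over $\mathbb Z_p$, let $K_p=\mathcal G(\mathbb Z_p)$, and let $K^p$ be sufficiently small. Fix a place $v\mid p$ of the reflex field $E$, with residue field $\mathbb F_q$, and put $k=\overline{\mathbb F}_q$. Let $\mathcal M$ be Kisin's smooth model over $O_{E_v}$ [Ki1], and $M=\mathcal M\otimes k$.

Fix a Borel pair in $\mathcal G$, with cocharacter group $X_*$, Weyl group $\Omega$ and half sum of positive roots $\rho$. Let $\mu$ be the dominant conjugate of the inverse of the Hodge cocharacter. It is minuscule, $\sigma^e\mu=\mu$, and $d=\langle2\rho,\mu\rangle$. (Measuring isogenies in the opposite direction replaces $\mu$ by the Hodge cocharacter.)

**(1.2)** A morphism of perfect schemes is called smooth if it is étale locally the perfection of a smooth morphism. Let $L^+$ be the positive Witt vector loop group of $\mathcal G$ over $k$, and $L^n$ its quotient modulo $p^n$. Let $\mathrm{Gr}$ be the affine Grassmannian [Zh1], [BS], with base point $o$. We write $\mathrm{inv}(go,g'o)=\nu$ if $g^{-1}g'\in L^+p^\nu L^+$ with $\nu$ dominant. The orbit $\mathrm{Gr}^\nu$ has dimension $\langle 2\rho,\nu\rangle$ and connected stabilizers.

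A *shtuka* over a perfect $k$-algebra $R$ is a $\mathcal G$-torsor $\mathcal E$ over $W(R)$ with an isomorphism $\varphi:\sigma^*\mathcal E[1/p]\to\mathcal E[1/p]$ of type $\mu$. The type is defined as follows. The modifications $y$ of $\mathcal E$ form a bundle with fibre $\mathrm{Gr}$ and a section $o$. This bundle has the automorphism $\Phi(y)=\varphi(\sigma^*y)$, and we require $\mathrm{inv}(o,\Phi o)=\mu$. In a trivialization, $\Phi=b\sigma$ with $b\in L^+p^\mu L^+$. Put
$$I(\mathcal E)=\{y:\mathrm{inv}(y,\Phi y)=\mu\}.$$
Let $I(\mathcal E)^{\nu,\eta}$ be the locus where $\mathrm{inv}(o,y)=\nu$ and $\mathrm{inv}(o,\Phi y)=\eta$. The superscripts $\nu$ and $\le\nu$ refer to the first invariant alone.

**(1.3)** Fix a symplectic embedding and tensors as in [Ki2, 1.3]. We get a finite unramified map from $\mathcal M$ to a Siegel moduli scheme, and an abelian scheme $A$ over $\mathcal M$. Its covariant Dieudonné module with tensors is a shtuka $\mathcal E$ on the perfection $M^{\rm pf}$. By [PR, §4], $\mathcal E$ is the special fibre of a shtuka on the v-sheaf of the $p$-adic completion of $\mathcal M$. The generic fibre of that shtuka corresponds to $T_pA$ with its tensors.

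Let $\mathcal I$ be the ind-scheme of triples $(x,x',f)$, where $x,x'\in\mathcal M$ and $f:A_x\to A_{x'}$ is a $p$-power quasi-isogeny. We require $f$ to respect level structures, and polarizations up to a scalar. The source and target maps $s,t$ are ind-proper. Let $I\subset\mathcal I\otimes k$ be the reduced closed locus where $f$ respects the crystalline tensors. In the setting of [BW], this is the reduced special fibre of $p$-Isog with the isogeny $p$ inverted.

By [Ki2, 1.3.11 and 1.4.4], the map $(x,x',f)\mapsto(x,f^{-1}\mathcal E_{x'})$ is a bijection $I(k)\to I(\mathcal E)(k)$. Both sides are ind-proper over $M$, so
$$I^{\rm pf}=I(\mathcal E).$$
Under this identification $t^*\mathcal E$ is the shtuka $y$. We obtain strata $I^{\nu,\eta}\subset I$.

**(1.4)** Let $\mathbb Z[I]$ be the group of $d$-cycles on $I$. Its product is
$$Z\cdot Z'=\mathrm{comp}_*\Delta_M^!(Z\times Z'),$$
where $\mathrm{comp}:I\times_{t,M,s}I\to I$ is composition and $\Delta_M^!$ is the refined Gysin map.

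Let $\mathcal H$ be the ring of compactly supported functions $K_p\backslash G(\mathbb Q_p)/K_p\to\mathbb Z$. A double coset defines a Hecke correspondence in $\mathcal I\otimes E_v$: the map $f$ respects the étale tensors, and $f^{-1}T_pA_{x'}$ has the given position relative to $T_pA_x$. By the crystalline comparison, the special fibre of its closure is supported on $I$. Specialization of cycles [Fu, 20.3] gives a ring homomorphism $h:\mathcal H\to\mathbb Z[I]$. The relative Frobenius isogenies $A_x\to A_x^{(q)}$ form a section of $s$, whose cycle is $\mathrm{Frob}$.

**(1.5)** Let $\mathfrak B_n$ be the stack over $k$ of $n$-truncated apertures attached to $(\mathcal G,\mu)$. We use two known facts.

(a) ([GM]) The stack $\mathfrak B_n$ is smooth, of finite type, with affine diagonal. For perfect $R$, the groupoid $\varprojlim\mathfrak B_n(R)$ is that of shtukas, and $\mathfrak B_n(R)$ is that of $n$-truncated displays. Explicitly, sending $g$ to the truncation of $b=gp^\mu$ is a smooth surjection $L^n\to\mathfrak B_n^{\rm pf}$. An isomorphism of the truncation of a shtuka with the image of $g$ lifts locally to a trivialization. This trivialization is well defined modulo $p^n$, and in it $b=g'p^\mu$ with $g'\equiv g \bmod p^n$.

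(b) ([IKY], [MY]) There are compatible smooth surjections $M\to\mathfrak B_n$ inducing the truncations of $\mathcal E$. The group scheme $A[p^n]$, with its Dieudonné module, is pulled back from $\mathfrak B_n$.

**(1.6)** Let $\Lambda$ be as in the main theorem, and let $\hat G\supset\hat T$ be the pinned dual group over $\Lambda$. Extend $r$ to $\hat G\rtimes\langle\tau^e\rangle$ by letting $\tau^e$ fix the highest weight line. Let $J$ be the algebra of morphisms $j:\hat G\tau\to\mathrm{End}(V)$ satisfying
$$j(gxg^{-1})=r(g)j(x)r(g)^{-1}.$$
It contains $\gamma:x\mapsto r(x^e)$. The Satake isomorphism identifies $\mathcal H\otimes\Lambda$ with the scalar functions in $J$. The Hecke polynomial is
$$H(X)=\det(X-q^{d/2}\gamma).$$
Its coefficients lie in $\mathcal H_{\mathbb Q}$ [We, §2].

## 2 A stratification of the space of $p$-isogenies

**(2.1) Lemma.** *Let $\nu,\eta$ be dominant. Consider the pairs $(y,w)$ with*
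$$\mathrm{inv}(o,y)=\nu,\qquad \mathrm{inv}(y,w)=\mu,\qquad\mathrm{inv}(o,w)=\eta.$$
*Such pairs exist if and only if $\eta-\nu\in\Omega\mu$. They then form one $L^+$-orbit, of dimension $\langle\rho,\nu+\mu+\eta\rangle$. The same holds with the two steps $\nu$ and $\mu$ interchanged.*

*Proof.* Take $y=p^\nu o$. Its stabilizer acts on the flag variety $p^\nu\mathrm{Gr}^\mu$ through the standard parabolic whose Levi subgroup centralizes $\nu$. Each orbit contains exactly one point $p^{\nu+\lambda}o$ with $\lambda\in\Omega\mu$ dominant for that Levi subgroup. Since $\mu$ is minuscule, this condition says that $\nu+\lambda$ is dominant.

The Borel orbit of this point is open in the parabolic orbit. Its dimension is
$$\#\{\alpha>0:\langle\alpha,\lambda\rangle=1\}=\langle\rho,\mu+\lambda\rangle.$$
Adding $\langle2\rho,\nu\rangle$ gives the formula. For the last assertion, read the triangle backwards and apply the opposition involution. ∎

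**(2.2)** Let $\Xi$ be the set of dominant pairs $(\nu,\eta)$ with $\eta-\nu,\ \eta-\sigma\nu\in\Omega\mu$. Put $m=\langle2\rho,\nu\rangle$ and
$$P^\nu=\{(z,y,w):\mathrm{inv}(o,z)=\mu,\ \mathrm{inv}(o,y)=\nu,\ \mathrm{inv}(z,w)=\sigma\nu\}.$$
This is smooth of dimension $d+2m$. Let $Q^\nu\subset P^\nu$ be the closed locus $\mathrm{inv}(y,w)=\mu$, and let $Q^{\nu,\eta}\subset Q^\nu$ be the locus $\mathrm{inv}(o,w)=\eta$.

By (2.1), $Q^{\nu,\eta}$ is non-empty exactly for $(\nu,\eta)\in\Xi$. It then fibres equivariantly over $\mathrm{Gr}^\eta$. The fibre is a product of two homogeneous spaces of the connected stabilizer of $w$, each of dimension $\langle\rho,\nu+\mu-\eta\rangle$. Hence $Q^{\nu,\eta}$ is smooth and irreducible of dimension $d+m$.

**(2.3)** Let $B=L^n\times L^n$. It is affine, so its two coordinates lift to elements $g_1,g_2\in L^+(B)$. Let $\mathcal E_B$ be the shtuka with $b=g_1p^\mu g_2$, and put $I_B=I(\mathcal E_B)$. We always bound $\nu$ first and then take $n$ large. Then $bo$ and $b\sigma(y)$, for $y\in \mathrm{Gr}^{\le\nu}$, do not depend on the lifts.

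**Lemma.** *The map*
$$\psi:B\times\mathrm{Gr}^\nu\to P^\nu,\qquad(g_1,g_2,y)\mapsto(bo,\,y,\,b\sigma y)$$
*is smooth and surjective with irreducible fibres.*

*Proof.* Locally on $\mathrm{Gr}^\nu$ write $y=gp^\nu o$ with $g\in L^+$, and replace $g_2$ by $g_2\sigma(g)$. Then $\psi$ becomes the product of the identity in $y$ with the composite
$$B\to L^n\times\mathrm{Gr}^{\sigma\nu}\to\{(z,w)\}.$$
The first arrow is an orbit map in $g_2$. The second, $(g_1,w')\mapsto(g_1p^\mu o,g_1p^\mu w')$, is a torsor under the stabilizer of $p^\mu o$. Both stabilizers are connected. ∎

Consequently $I_B^{\nu,\eta}=\psi^{-1}(Q^{\nu,\eta})$ is smooth and irreducible of dimension $\dim B$ for $(\nu,\eta)\in\Xi$, and is empty otherwise.

**(2.4)** Put $\tilde M=(M^{\rm pf}\times_{\mathfrak B_n^{\rm pf}}L^n)\times L^n$. Let $\alpha:\tilde M\to M^{\rm pf}$ be the projection, and define $\beta:\tilde M\to B$ by
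$$\beta(x,g,g')=(g'^{-1}g,\ \sigma g').$$
Both maps are smooth and surjective by (1.5). Change the trivializations of (1.5)(a) by $g'$. This identifies $\alpha^*I^{\le\nu}$ with $\beta^*I_B^{\le\nu}$, compatibly with the strata. Non-emptiness, dimension and normality of the perfected strata can therefore be read off on $B$. We obtain:

**Theorem.** *The stratum $I^{\nu,\eta}$ is non-empty if and only if $(\nu,\eta)\in\Xi$. Its irreducible components are pairwise disjoint and have dimension $d$.*

Thus the closures of these components form a basis of $\mathbb Z[I]$. We define $Z_{\nu,\eta}$ as the sum of those belonging to $I^{\nu,\eta}$, and $\mathcal Z$ as the span of the $Z_{\nu,\eta}$.

**(2.5)** Perfection loses powers of $p$ in multiplicities, so we need a statement before perfection. Let $M_n^{(2)}=M\times_{\mathfrak B_n}M$. This is a smooth $k$-scheme with smooth projections $p_1,p_2$ to $M$.

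**Lemma.** *For $n$ large, the following hold.*

(1) *Transport of $y$ along the isomorphism of truncations defines an isomorphism of schemes $p_1^*I^{\le\nu}\cong p_2^*I^{\le\nu}$ preserving the strata.*

(2) *If $D,D'$ are components of the same stratum of $I^{\le \nu}$, then $p_1^{-1}D\cap p_2^{-1}D'$ is non-empty and open in the pulled back stratum.*

(3) *A cycle $Z$ on $I^{\le\nu}$ with $p_1^*Z=p_2^*Z$ is a linear combination of the $Z_{\nu',\eta}$.*

*Proof.* Choose $N$ such that $p^Nf$ and $p^Nf^{-1}$ are isogenies on $I^{\le\nu}$. The map $f\mapsto\ker(p^Nf)$ sends $I^{\le\nu}$ to the $M$-scheme of finite locally free subgroups of $A[p^{2N}]$. This map is proper, and by (1.3) it is unramified and injective on $k$-points. Hence it is a closed immersion.

By (1.5)(b), the two pullbacks of $I^{\le\nu}$ are then closed subschemes of the same scheme. They are reduced because the $p_i$ are smooth. They have the same points and strata by (2.3) and (2.4). This proves (1).

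The preimages of $D$ and $D'$ over $\tilde M$ have non-empty open images in one irreducible stratum of $I_B$. These images meet. Since $\tilde M\times_B\tilde M$ maps to $M_n^{(2)}$, we get (2).

Smooth pullback preserves multiplicities, so (2) implies (3). ∎

**(2.6) Proposition.** *Suppose $G^{\rm ad}$ is $\mathbb Q$-simple. A cycle in $\mathbb Z[I]$ lies in $\mathcal Z$ if and only if its pullback to the tower over all $K^p$ is $G(\mathbb A_f^p)$-invariant.*

*Proof.* The strata are invariant because $\mathcal E$ is equivariant. Conversely, let $D,D'$ be components of $I^{\nu,\eta}$. Take an uncountable algebraically closed field $k'\supset k$ and a point $(x,y)\in D(k')$ over the generic point of $D$.

For large $n$, consider the points of $M_n^{(2)}$ over $x$ which transport $y$ into $D'$. By (2.5)(2) and the openness of $p_1$, they form a non-empty $k'$-scheme of finite type. As $k'$ is uncountable, the inverse limit of these sets of $k'$-points is non-empty. So some point of $D'(k')$ is isomorphic to $(x,y)$ as a shtuka with a modification.

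Let $\mathrm{Ig}$ classify points $x'$ of the tower with an isomorphism $\mathcal E_x\cong\mathcal E_{x'}$. Transport of $y$ gives an equivariant map from $\mathrm{Ig}$ to the stratum, meeting both $D$ and $D'$. The multiplicity of a cycle is locally constant on the stratum by (2.4). It therefore suffices to show that invariant locally constant functions on $\mathrm{Ig}$ are constant.

By (1.3), $\mathrm{Ig}$ depends only on the class $b$ of the isocrystal of $x$. It is thus the base change to $k'$ of the Igusa variety of $b$.

If $b$ is not basic, [KS, Theorem A] describes $H^0(\mathrm{Ig},\overline{\mathbb Q}_\ell)$ as a $G(\mathbb A_f^p)$-module. It is the direct sum of the restrictions of the automorphic characters of $G(\mathbb A)$ trivial on $G(\mathbb R)_+$. Weak approximation holds at $\{p,\infty\}$ because $G$ is unramified at $p$. So only the trivial character is trivial on $G(\mathbb A_f^p)$.

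If $b$ is basic, uniformization [Km] gives $\mathrm{Ig}=G'(\mathbb Q)\backslash(G'(\mathbb Q_p)\times G(\mathbb A_f^p))$ for an inner form $G'$. We conclude by weak approximation for $G'$ at $p$. ∎

This proposition is not used below.

## 3 Relative traces

**(3.1)** We use étale $\Lambda$-sheaves and derived functors, and we trivialize Tate twists. Identities between classes may be checked modulo all powers of $\ell$.

For $f:Z\to Z_0$ and a complex $N$ on $Z_0$, put $\mathbb H(Z/Z_0;N)=H^0(Z,f^!N)$. We omit $N$ if $N=\Lambda$. For proper $f$ this group is $\mathrm{Hom}(f_*\Lambda,N)$. These groups have the base change, proper pushforward and product of a commutative bivariant theory [FM].

If $Z_0$ is smooth of pure dimension $\delta$ and $\dim Z\le\delta$, then $\mathbb H(Z/Z_0)$ is the group of $\delta$-cycles on $Z$ with coefficients in $\Lambda$. In particular $\mathbb H(I/M)=\Lambda[I]$, taking the colimit over bounded parts. Cycle classes commute with refined Gysin maps, so the product (1.4) is
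$$Z\cdot Z'=\mathrm{comp}_*(t^*Z'\cdot Z).$$
On perfect schemes, fundamental classes are defined up to powers of $p$, which are units of $\Lambda$.

**(3.2)** Let $\pi:Y\to Z_0$ be proper and let $L$ be universally locally acyclic (ULA) over $Z_0$, with relative dual $\mathbb DL$. Let $(c_1,c_2):C\to Y\times_{Z_0}Y$ be proper. A cohomological correspondence $u:c_1^*L\to c_2^!L$ is the same as a class
$$[u]\in\mathbb H(C/Y\times_{Z_0}Y;\ \mathbb DL\boxtimes L).$$
Let $\Delta$ be the diagonal, $F=\Delta^{-1}C$ the fixed locus, and $\mathrm{ev}:\mathbb DL\otimes L\to\pi^!\Lambda$ the evaluation. The *trace* of $u$ is
$$\mathrm{tr}(u)=\Delta^*[u]\cdot\mathrm{ev}\in\mathbb H(F/Z_0).$$
It has the following properties. See [LZ, §2] for the first four and [Va, §2] for the last.

(T1) It is additive, and invariant under cyclic permutation with morphisms of sheaves.

(T2) It commutes with base change in $Z_0$.

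(T3) It commutes with proper pushforward of correspondences.

(T4) It is local on $Y$. Where $\pi$ is smooth and $L$ is a shift of $\Lambda$, it equals $\Delta^*[u]$ up to a unit.

(T5) If $Z_0=\mathrm{Spec}\,k$, $Y$ is defined over $\mathbb F_p$, and $u:\sigma^*L\to L$ is a Frobenius correspondence, then $\mathrm{tr}(u)=\sum_{y\in Y(\mathbb F_p)}\mathrm{Tr}(u_y)[y]$.

**(3.3) Lemma.** *Let also $\pi':Y'\to Y$ be proper and $L'$ be ULA over $Y$. Let $u'$ be a cohomological correspondence over the base $C$ from $c_1^*(Y',L')$ to $c_2^*(Y',L')$. Let $u\otimes u'$ be the self-correspondence of $\pi'^*L\otimes L'$ obtained by applying $u'$ and then $u$. Then*
$$\mathrm{tr}(u\otimes u')=\mathrm{tr}(u'|_F)\cdot\mathrm{tr}(u).$$

*Proof.* Since $L'$ is ULA over $Y$, the dual of $\pi'^*L\otimes L'$ over $Z_0$ is $\pi'^*\mathbb DL\otimes\mathbb D_{Y'/Y}L'$. Its evaluation map is $\mathrm{ev}'\cdot\mathrm{ev}$. Under this identification,
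$$[u\otimes u']=[u']\cdot(\pi'\times\pi')^*[u].$$
Pulling back along the diagonal $\Delta'$ of $Y'$ gives
$$\mathrm{tr}(u\otimes u')=\Delta'^*[u']\cdot\pi'^*\Delta^*[u]\cdot\mathrm{ev}'\cdot\mathrm{ev}.$$
Commutativity of the product for the fibre square of $F$ and $Y'$ over $Y$ replaces the two middle factors by $\mathrm{ev}'|_F\cdot\Delta^*[u]$. This is the assertion. ∎

**(3.4)** Traces are also defined for v-sheaves, because ULA objects are dualizable there [FS, IV.2.23], and (T2) holds. Pullback from a scheme to the v-sheaf of its $p$-adic completion commutes with inverse images, tensor products and proper direct images [Sch, §27]. Hence it preserves the traces above. On perfect schemes this pullback is fully faithful [GL, §4].

## 4 Cycles attached to the Satake category

**(4.1)** We use the geometric Satake equivalence [FS, VI]. It identifies the $L^+$-equivariant flat perverse $\Lambda$-sheaves on $\mathrm{Gr}$, under convolution, with the representations of $\hat G$ on finite free $\Lambda$-modules. We use the same letter for both objects, and write $|W|$ for the parity of the support of $W$. We need these standard properties.

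- Convolution with $V$ is perverse t-exact.
- The Weyl module $\Delta_\nu$ and the dual Weyl module $\nabla_\nu$ are ${}^pH^0$ of the $!$-extension and the $*$-extension of $\Lambda[m]$ from $\mathrm{Gr}^\nu$.
- The functor $\sigma_*$ corresponds to $W\mapsto W^\sigma$, where $g$ acts on $W^\sigma=W$ through $\tau(g)$.

The last identification is normalized with $\sqrt p$ as usual (see [FS, VI.11] and [XZ, §3]), with the following effect. Suppose $W$ extends to $\hat G\rtimes\langle\tau\rangle$, with character $\chi_W\in\mathcal H\otimes\Lambda$ on $\hat G\tau$. The action of $\tau$ is a map $\theta:W\to\sigma_*W$, and its trace function on $G(\mathbb Q_p)/K_p$ is $(-1)^{|W|}\chi_W$.

Let $\mathcal V=V[-d]$ be the constant sheaf on $\mathrm{Gr}^\mu$, and put
$$J(W)=\mathrm{Hom}_{\hat G}(W\otimes V,\ V\otimes W^\sigma)=\mathrm{Hom}(W*\mathcal V,\ \mathcal V*\sigma_*W).$$
For $a_i\in J(W_i)$, put $a_1a_2=(a_1\otimes1)\circ(1\otimes a_2)\in J(W_1\otimes W_2)$.

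**(4.2)** Let $Y$ be a bundle of affine Grassmannians. We tacitly replace it by bounded parts containing the supports in use. For a section $z$, let $W(z,\cdot)$ be the sheaf $W$ centred at $z$. It is ULA over the base. Let
$$C=\{(y,w):\mathrm{inv}(y,w)=\mu\},$$
with projections $c_1,c_2$. Given $a\in J(W)$ and sections $z,z'$ with $\mathrm{inv}(z,z')=\mu$, define
$$u_a(z,z'):\ c_{2*}c_1^*W(z,\cdot)=(W*\mathcal V)(z,\cdot)\xrightarrow{\ a\ }(\mathcal V*\sigma_*W)(z,\cdot)\longrightarrow(\sigma_*W)(z',\cdot).$$
The last arrow restricts the intermediate point of the convolution to $z'$.

For a shtuka, take $(z,z')=(o,\Phi o)$. Then $(\sigma_*W)(\Phi o,\cdot)=\Phi_*W(o,\cdot)$. So $u_a$ is a self-correspondence of $W(o,\cdot)$, supported on $(c_1,\Phi^{-1}c_2)$. Its fixed locus is $\{y:\mathrm{inv}(y,\Phi y)=\mu\}$. We denote its traces for $\mathcal E$ and $\mathcal E_B$ by
$$S(a)\in\mathbb H(I/M)=\Lambda[I],\qquad S_B(a)\in\mathbb H(I_B/B).$$

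**(4.3) Proposition.** *We have $S(a)\in\mathcal Z\otimes\Lambda$.*

*Proof.* A sufficiently deep congruence subgroup of $L^+$ is connected and acts trivially on all the supports. So in a trivialization, $u_a$ depends only on $g_1,g_2$ modulo $p^n$. By (T2), $\alpha^*S(a)=\beta^*S_B(a)$.

Hence $p_1^*S(a)$ and $p_2^*S(a)$ agree after pullback along the smooth surjection $\tilde M\times_B\tilde M\to(M_n^{(2)})^{\rm pf}$. This pullback is injective on top-dimensional cycles, so (2.5)(3) applies. ∎

**(4.4) Proposition.** *We have $S(a_1a_2)=S(a_1)\cdot S(a_2)$.*

*Proof.* On $Y'=\{(y_1,y_2)\}$ consider the sheaf $W_1(o,y_1)\otimes W_2(y_1,y_2)$. Apply (3.3) to the projection to $y_1$. Take $u=u_{a_1}(o,\Phi o)$, and over a point $(y_1,w_1)\in C$ take $u'=u_{a_2}(y_1,w_1)$. In both, the target is transported by $\Phi^{-1}$.

On the fixed locus $I$ of $u$ we have $w_1=\Phi y_1$. There $u'$ is the correspondence (4.2) of the shtuka $t^*\mathcal E$. Thus
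$$\mathrm{tr}(u\otimes u')=t^*S(a_2)\cdot S(a_1)\quad\text{on } I\times_{t,M,s}I.$$

Now push forward along $(y_1,y_2)\mapsto y_2$. On fixed loci this map is $\mathrm{comp}$. The sheaf becomes $(W_1*W_2)(o,\cdot)$. By the definition of convolution, applying $u'$ and then $u$ becomes
$$W_1*W_2*\mathcal V\xrightarrow{1*a_2}W_1*\mathcal V*\sigma_*W_2\xrightarrow{a_1*1}\mathcal V*\sigma_*W_1*\sigma_*W_2,$$
followed by restriction of the first intermediate point to $\Phi o$. This is $u_{a_1a_2}$. We conclude by (T3) and (3.1). ∎

**(4.5)** Put $J_\nu=\mathrm{Hom}_{\hat G}(\Delta_\nu\otimes V,\ V\otimes\nabla_\nu^\sigma)$. Suppose $W$ is supported on $\mathrm{Gr}^{\le\nu}$ and restricts to $\Lambda[m]$ on $\mathrm{Gr}^\nu$. The maps $\Delta_\nu\to W\to\nabla_\nu$ send $a\in J(W)$ to an element $\bar a\in J_\nu$.

**Proposition.** *The module $J_\nu$ has a basis $(e_\eta)$ indexed by the $\eta$ with $(\nu,\eta)\in\Xi$, with the following property. For $W$ and $a$ as above, $S(a)$ is supported on $I^{\le\nu}$, and its coefficient at $Z_{\nu,\eta}$ is a unit times the coefficient of $\bar a$ at $e_\eta$.*

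*Proof.* Let $m_1$ and $m_2$ be the projections to $w$ from the smooth varieties
$$\{(y,w):\mathrm{inv}(o,y)=\nu,\ \mathrm{inv}(y,w)=\mu\},\qquad\{(z,w):\mathrm{inv}(o,z)=\mu,\ \mathrm{inv}(z,w)=\sigma\nu\}.$$
Both have dimension $d+m$, and their fibre product is $Q^\nu$.

By t-exactness, $m_{1!}\Lambda[d+m]$ lies in perverse degrees $\le0$, with ${}^pH^0$ equal to $\Delta_\nu\otimes V$. Likewise $m_{2*}\Lambda[d+m]$ lies in perverse degrees $\ge0$, with ${}^pH^0$ equal to $V\otimes\nabla_\nu^\sigma$. Therefore
$$J_\nu=\mathrm{Hom}(m_{1!}\Lambda,m_{2*}\Lambda)=H^{\rm BM}_{2(d+m)}(Q^\nu)=H^{2m}_{Q^\nu}(P^\nu).$$
By (2.2), the classes $e_\eta$ of the closures of the $Q^{\nu,\eta}$ form a basis.

Now work over $B$ and restrict $u_a$ to the open part where $y$ and $\Phi^{-1}w$ lie in $\mathrm{Gr}^\nu$. Both sheaves are constant there. By construction, $[u_a]$ is the pullback of $\bar a\in H^{2m}_{Q^\nu}(P^\nu)$ along $z=bo$. Restricting to the diagonal means putting $w=b\sigma y$. So by (T4), $S_B(a)|_{I_B^\nu}$ is a unit times $\psi^*\bar a$.

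By (2.3), $\psi^*e_\eta$ is a unit times the class of the closure of $I_B^{\nu,\eta}$. The claim follows from $\alpha^*S(a)=\beta^*S_B(a)$. ∎

## 5 Hecke correspondences and Frobenius

**(5.1)** Let $O$ be the ring of integers of $\mathbb C_p$. A perfectoid point of $\mathrm{Spd}\,O$ gives two divisors on the curve $\mathcal Y_{[0,\infty)}$: the divisor $D_0=\{p=0\}$ and the untilt $D_1$. They are disjoint over $\mathbb C_p$ and equal over $k$. Regard $W$ as a sheaf on modifications along $D_0$, and $\mathcal V$ as the constant sheaf on modifications of type $\mu$ along $D_1$. We use fusion in the following form.

(F) *The tautological isomorphism $W*\mathcal V\cong\mathcal V*W$ over $\mathbb C_p$ extends over $\mathrm{Spd}\,O$. Its special fibre is $(-1)^{d|W|}$ times the symmetry of $\mathrm{Rep}\,\hat G$.*

This is the restriction to $\mathrm{Spd}\,k\times\mathrm{Spd}\,O$ of the fusion isomorphism of [FS, VI.9], in the integral form used in [Wu, §3]. See also [ALWY]. The sign is the parity correction in the definition of the symmetry.

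**(5.2) Proposition.** *Let $W$ be a representation of $\hat G\rtimes\langle\tau\rangle$ of pure parity. Let $a_W\in J(W)$ be the symmetry followed by $1\otimes\theta$. Then*
$$S(a_W)=(-1)^{(d+1)|W|}\,h(\chi_W).$$

*Proof.* Let $\mathfrak M$ be the v-sheaf of the $p$-adic completion of $\mathcal M\otimes O$. It carries the shtuka of (1.3), with leg $D_1$. Let $Y\to\mathfrak M$ be the bundle of its bounded modifications along $D_0$. Now $\Phi o$ is a modification of $o$ of type $\mu$ along $D_1$, and $\Phi$ identifies $Y$ with the corresponding bundle $Y_1$ for $\Phi o$.

Let $C\subset Y\times_{\mathfrak M}Y_1$ be the locus where $w$ is a modification of $y$ of type $\mu$ along $D_1$. Repeat (4.2), with the isomorphism (F) followed by $\theta$ in place of $a$. We get a fixed locus $s:\mathfrak F\to\mathfrak M$, which is proper, and a trace $\xi\in\mathbb H(\mathfrak F/\mathfrak M)$.

*The special fibre.* By (F), (T2) and (3.4), the special fibre of $\xi$ is the image of $(-1)^{d|W|}S(a_W)$.

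*The generic fibre.* Here $D_0$ and $D_1$ are disjoint, so $C$ is the graph of an isomorphism $Y\cong Y_1$. At a geometric point, a trivialization of the Tate module turns $\Phi$ into $\sigma$ and our correspondence into $\theta$. Thus the generic fibre of $\mathfrak F$ is the finite étale cover given by the Hecke correspondences within the bound. By (T5) and (4.1), $\xi$ is there the function $(-1)^{|W|}\chi_W$.

*Comparison.* Let $\Gamma\subset\mathcal I$ be the union of the closures of the Hecke correspondences in the support of $\chi_W$. Each closure is flat of relative dimension $d$. Since $\mathcal M$ is smooth, each has a fundamental class in $\mathbb H(\Gamma/\mathcal M)$, compatible with base change [SGA4, XVIII 2.9]. Let $\zeta$ be the combination of these classes given by $\chi_W$. Its special fibre is $h(\chi_W)$.

The quasi-isogeny on $\Gamma$ induces a modification of shtukas along $D_0$. It respects the tensors, as one checks at geometric points: étale tensors in characteristic zero and crystalline tensors in characteristic $p$. After enlarging the bound, the v-sheaf of the completion of $\Gamma\otimes O$ therefore maps to $\mathfrak F$. Push $\zeta$ forward along this map. Then $\xi$ and $(-1)^{|W|}\zeta$ agree on the generic fibre.

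Let $\iota$ denote the inclusion of the generic fibre. On $\mathrm{Spd}\,O$ we have $\Lambda=\iota_*\Lambda$; this is the case of the trivial group in [AGLR, §6]. By smooth base change [Sch, §§23–24], the same holds on $\mathfrak M$. Hence
$$\mathbb H(\mathfrak F/\mathfrak M)=\mathrm{Hom}(s_*\Lambda,\iota_*\Lambda)=\mathrm{Hom}(\iota^*s_*\Lambda,\Lambda).$$
So $\xi=(-1)^{|W|}\zeta$ on all of $\mathfrak M$. Restrict to the special fibre and use the full faithfulness in (3.4). ∎

**(5.3) Proposition.** *Let $W=V\otimes V^\sigma\otimes\dots\otimes V^{\sigma^{e-1}}$, and let*
$$a_F=1\otimes r(\tau^e):\ W\otimes V\to W\otimes V^{\sigma^e}=V\otimes W^\sigma.$$
*Then $S(a_F)$ is a $\Lambda$-multiple of $\mathrm{Frob}$.*

*Proof.* The sheaf $W(o,\cdot)$ is the direct image of a shifted constant sheaf on the space of chains $o=y_0,y_1,\dots,y_e$ with $\mathrm{inv}(y_i,y_{i+1})=\sigma^i\mu$. Up to a scalar, $a_F$ is the identity of the convolution of $e+1$ such steps.

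Hence $u_{a_F}$ is the direct image of a correspondence supported on the chains $(y_1,\dots,y_e,w)$ with $y_1=\Phi o$. Its two maps send such a chain to $(y_1,\dots,y_e)$ and to $\Phi^{-1}(y_2,\dots,y_e,w)$. Its fixed locus is the section $y_i=\Phi^io$.

The trace is thus a locally constant function on the base. As in (4.3), it comes from the connected scheme $B$, so it is constant. By (T3), $S(a_F)$ is this constant times the section $y=\Phi^eo$, which is $\mathrm{Frob}$. ∎

## 6 The ring of Hecke cycles

**(6.1)** Let $\epsilon=2\rho((-1)^{d+1})$, a central element of $\hat G$. For $a\in J(W)$ define
$$j_a(g\tau)=\mathrm{Tr}_W\big((1\otimes g\epsilon)\circ a\big)\in\mathrm{End}(V).$$
Here $g\epsilon$ acts on the module $W$ by the untwisted action, and $\mathrm{Tr}_W$ contracts the two factors $W$. Equivariance of $a$ gives $j_a\in J$. Directly from the definition,
$$j_{a_1a_2}=j_{a_1}j_{a_2},\qquad j_{a_W}=(-1)^{(d+1)|W|}\chi_W,\qquad j_{a_F}=\gamma .$$
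For the last formula, use $(g\tau)^e=g\,\tau(g)\cdots\tau^{e-1}(g)\,\tau^e$ and $r(\epsilon)=(-1)^{d(d+1)}=1$.

**(6.2) Main Theorem.** *The group $\mathcal Z$ is a subring of $\mathbb Z[I]$ containing $h(\mathcal H)$ and $\mathrm{Frob}$. There is a unique isomorphism of $\Lambda$-algebras*
$$S:J\xrightarrow{\ \sim\ }\mathcal Z\otimes\Lambda\qquad\text{with } S(j_a)=S(a).$$
*It restricts to $h$ on $\mathcal H\otimes\Lambda$, and $S(q^{d/2}\gamma)=\mathrm{Frob}$.*

*Proof. Definition of $S$.* By Peter–Weyl, the maps $a\mapsto j_a$ give an isomorphism
$$\bigoplus_\nu J(\Delta_\nu)[1/\ell]\cong J[1/\ell].$$
Define $S$ on $J[1/\ell]$ through this decomposition. For any $W$, some $\ell^N\mathrm{id}_W$ is a sum of maps factoring through Weyl modules. Both $j_a$ and $S(a)$ are additive and cyclically invariant, the latter by (T1). Hence $S(j_a)=S(a)$ for all $W$ and all $a\in J(W)$. By (4.4), $S$ is multiplicative.

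*A basis of $\mathcal Z\otimes\Lambda$.* Let $T_\nu$ be the indecomposable tilting module over $\Lambda$ of highest weight $\nu$ [Ja, II.E]. The quotient $T_\nu/\Delta_\nu$ has a Weyl filtration, and $\ker(T_\nu\to\nabla_\nu)$ has a good filtration. The minuscule module $V$ is tilting, so tensoring with it preserves both kinds of filtration. Moreover $\mathrm{Ext}^1$ from a module of the first kind to one of the second kind vanishes [Ja, II.4, II.B]. Therefore $J(T_\nu)\to J_\nu$ is surjective.

Lift each $e_\eta$ to $a_{\nu,\eta}\in J(T_\nu)$, and put $j_{\nu,\eta}=j_{a_{\nu,\eta}}$. By (4.3) and (4.5),
$$S(j_{\nu,\eta})\in\Lambda^\times Z_{\nu,\eta}+\sum_{\nu'<\nu,\ \eta'}\Lambda Z_{\nu',\eta'}.$$
Only finitely many dominant $\nu'$ lie below a given $\nu$. So the $S(j_{\nu,\eta})$ form a basis of $\mathcal Z\otimes\Lambda$.

*A basis of $J$.* After inverting $\ell$, the module $T_\nu$ is the sum of $\Delta_\nu$ and irreducibles of smaller highest weight. So the $j_{\nu,\eta}$ form a basis of $J[1/\ell]$. To see that they span $J$, it suffices to show that they remain linearly independent as functions over the residue field of $\Lambda$.

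Suppose there is a relation, and let $\nu$ be maximal among the indices occurring. Restrict to $\hat T\tau$ and take the coefficient of the character $\nu$. We get a non-zero equivariant map $\bar a:\Delta_\nu\otimes V\to V\otimes\nabla_\nu^\sigma$ over the residue field whose component $V\to V$ between the two highest weight lines is zero.

By Frobenius reciprocity, $\bar a$ is determined by its composite with the projection of $\nabla_\nu^\sigma$ onto its highest weight line. This composite is equivariant for the negative Borel subgroup. Under that subgroup, $\Delta_\nu\otimes V$ is generated by the highest weight line of $\Delta_\nu$ tensored with $V$. Hence $\bar a=0$, a contradiction.

Thus $S:J\to\mathcal Z\otimes\Lambda$ is an isomorphism.

*Hecke operators.* The characters $\chi_W$ span $\mathcal H\otimes\Lambda[1/\ell]$. So $S$ extends $h$, by (5.2) and (6.1).

*Frobenius.* By (5.3), $S(\gamma)=c\,\mathrm{Frob}$ for some $c\in\Lambda$. By Cayley–Hamilton, $c\,\mathrm{Frob}$ is a root of $\det(X-\gamma)$.

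On the ring generated by $h(\mathcal H)$ and $\mathrm{Frob}$, the degrees of $s$ and of $t$ are ring homomorphisms. On $\mathcal H$ both are evaluation at $2\rho(\sqrt p)\tau$, the parameter of the trivial representation. On $\mathrm{Frob}$ they take the values $1$ and $q^d$. Hence $c$ and $cq^d$ are eigenvalues of $r(2\rho(\sqrt q)\tau^e)$.

These eigenvalues are roots of unity times $q^{\langle\rho,\lambda\rangle}$ with $\lambda\in\Omega\mu$. The ratio $q^d$ occurs only between the highest and the lowest weight. So $cq^d$ is the eigenvalue $q^{d/2}$ on the highest weight line, and $S(q^{d/2}\gamma)=\mathrm{Frob}$.

Finally $\mathcal Z=(\mathcal Z\otimes\Lambda)\cap\mathbb Z[I]$, which gives the assertions over $\mathbb Z$. ∎

**(6.3)** Let $H^{\rm red}$ be the product of the distinct monic irreducible factors of $H$ over the fraction field of $\mathcal H_{\mathbb Q}$. Since $\mathcal H_{\mathbb Q}$ is a normal domain, $H^{\rm red}\in\mathcal H_{\mathbb Q}[X]$. For $\lambda\in X_*$, let $\bar\lambda\in X_*\otimes\mathbb Q$ be the average of its $\sigma$-orbit.

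**Corollary.** *The kernel of $\mathcal H_{\mathbb Q}[X]\to\mathbb Q[I]$, $X\mapsto\mathrm{Frob}$, is generated by $H^{\rm red}$. We have $H=H^{\rm red}$ if and only if distinct $\sigma^e$-orbits in $\Omega\mu$ have distinct averages.*

*Proof.* By (6.2), the kernel is the annihilator of $q^{d/2}\gamma$. In characteristic zero the conjugates of $\hat T\tau$ are dense in $\hat G\tau$, and $\gamma$ is semisimple on $\hat T\tau$. So the minimal polynomial of $q^{d/2}\gamma$ at the generic point is the squarefree part of $H$. Division by this monic polynomial gives the first claim.

The element $\tau^e$ permutes a weight basis of $V$ ([We, §2], [Le, §2]). A $\sigma^e$-orbit of length $l$ through $\lambda$ therefore contributes the factor
$$X^l-q^{ld/2}[\,le\bar\lambda\,]$$
to the Satake transform of $H$. Its roots in the group algebra $\overline{\mathbb Q}[X_*\otimes\mathbb Q]$ are $\omega q^{d/2}[e\bar\lambda]$ with $\omega^l=1$. Two such factors share a root exactly when the averages agree. ∎

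**(6.4) Examples.** (1) Let $G$ be a unitary similitude group of signature $(a,b)$ with $a>b\ge1$ and $p$ inert. Put $n=a+b$ and $l=[n/2]$. Here $e=2$ and $\sigma^2$ acts trivially. The weights correspond to the subsets $\Sigma\subset\{1,\dots,n\}$ with $b$ elements. The average of a weight records the vector $(1_\Sigma(i)-1_\Sigma(n+1-i))_{i\le l}$. Hence
$$\deg H^{\rm red}=\sum_i2^i\binom li,\qquad \deg H=\binom nb .$$
The sum runs over $0\le i\le b$, with $i\equiv b \bmod 2$ if $n$ is even.

For $b=1$ the two degrees agree. For $b\ge2$, exchanging one pair $\{i,n+1-i\}\subset\Sigma$ for another does not change the average, so $H\neq H^{\rm red}$. For example, signature $(4,2)$ gives degree $13$ instead of $15$.

(2) For a Hilbert modular variety of dimension $g$ with $p$ inert, $e=1$ and the weights are the subsets of $\mathbb Z/g$. The average records only the cardinality. Each cardinality other than $0$ and $g$ admits an orbit of length $g$. So $\deg H^{\rm red}=2+g(g-1)$.

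**(6.5)** We return to the groups of [BW]. The ring $\mathcal Z$ is graded by the multiplicator, that is, the $p$-adic valuation of the similitude factor. A superscript "ev" denotes the part of even multiplicator, which is everything when $n$ is odd.

**Corollary.** *For signature $(n-1,1)$ with $n\ge3$ and $p$ inert, the ring $\mathcal Z$ is commutative, and*
$$\mathcal H^{\rm ev}_{\mathbb Q}[X]/(H)\xrightarrow{\ \sim\ }\mathcal Z^{\rm ev}\otimes\mathbb Q,\qquad X\mapsto\mathrm{Frob}.$$

*Proof.* Injectivity follows from (6.3) and (6.4). For the rest we may work in $J\otimes\overline{\mathbb Q}_\ell$, since $S$ respects the gradings.

The weights of $V$ have distinct restrictions to $\hat T^\sigma$. So any $j\in J$ is diagonal on $\hat T\tau$, which gives commutativity. Its entries $j_1,\dots,j_n$ lie in $\overline{\mathbb Q}_\ell[X_*^\sigma]$ and are permuted by $\Omega^\sigma$. The even part of this ring is $\overline{\mathbb Q}_\ell[x_0^{\pm1},x_1^{\pm1},\dots,x_l^{\pm1}]$, where $\Omega^\sigma$ fixes $x_0$ and permutes and inverts the other variables. The entries of $\gamma$ are the $x_0x_i^{\pm1}$, together with a middle entry $x_0$ if $n$ is odd.

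Let $j$ be even. The entry $j_1$ is invariant under the stabilizer of $x_1$. The invariants of that stabilizer are generated by $x_1$ over the invariants of $\Omega^\sigma$. After subtracting a polynomial in $\gamma$, we may thus assume $j_1=0$. Then all entries other than the middle one vanish, and we are done if $n$ is even.

Let $n=2l+1$. At a point of $\hat T\tau$ with $x_1=1$, the stabilizer in $\hat G$ contains an $SO_3$ acting irreducibly on the sum of the weight lines $1,l+1,n$. By Schur's lemma, $j_{l+1}=j_1=0$ there. The $\Omega^\sigma$-invariant function $j_{l+1}$ is therefore divisible by $\prod_i(2-x_i-x_i^{-1})$. So $j$ is a multiple, by an element of the Hecke algebra, of
$$\prod_{i=1}^l(\gamma-x_0x_i)(\gamma-x_0x_i^{-1}).$$
This is a polynomial in $\gamma$ with invariant coefficients. ∎

## Bibliography

[AGLR] J. Anschütz, I. Gleason, J. Lourenço, T. Richarz: *On the p-adic theory of local models*, arXiv:2201.01234.

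[ALWY] J. Anschütz, J. Lourenço, Z. Wu, J. Yu: *Gaitsgory's central functor and the Arkhipov–Bezrukavnikov equivalence in mixed characteristic*, arXiv:2311.04043.

[BR] D. Blasius, J. Rogawski: *Zeta functions of Shimura varieties*, Proc. Symp. Pure Math. **55**, part 2 (1994).

[BS] B. Bhatt, P. Scholze: *Projectivity of the Witt vector affine Grassmannian*, Invent. Math. **209** (2017).

[BW] O. Bültel, T. Wedhorn: *Congruence relations for Shimura varieties associated to some unitary groups*, J. Inst. Math. Jussieu **5** (2006).

[DHKZ] P. Daniels, P. van Hoften, D. Kim, M. Zhang: *Igusa stacks and the cohomology of Shimura varieties II*, arXiv:2603.24921.

[FC] G. Faltings, C.-L. Chai: *Degeneration of abelian varieties*, Springer (1990).

[FM] W. Fulton, R. MacPherson: *Categorical framework for the study of singular spaces*, Mem. AMS **243** (1981).

[FS] L. Fargues, P. Scholze: *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.

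[Fu] W. Fulton: *Intersection theory*, 2nd ed., Springer (1998).

[GL] I. Gleason, J. Lourenço: *Tubular neighborhoods of local models*, arXiv:2204.05526.

[GM] Z. Gardner, K. Madapusi: *An algebraicity conjecture of Drinfeld and the moduli of p-divisible groups*, arXiv:2412.10226.

[IKY] N. Imai, H. Kato, A. Youcis: *The prismatic realization functor for Shimura varieties of abelian type*, arXiv:2310.08472.

[Ja] J. C. Jantzen: *Representations of algebraic groups*, 2nd ed., AMS (2003).

[Ki1] M. Kisin: *Integral models for Shimura varieties of abelian type*, J. AMS **23** (2010).

[Ki2] M. Kisin: *Mod p points on Shimura varieties of abelian type*, J. AMS **30** (2017).

[Km] W. Kim: *Rapoport–Zink uniformization of Hodge-type Shimura varieties*, Forum Math. Sigma **6** (2018).

[Ks] J.-S. Koskivirta: *Congruence relations for Shimura varieties associated to unitary groups*, arXiv:1211.1758.

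[KS] A. Kret, S. W. Shin: *$H^0$ of Igusa varieties via automorphic forms*, arXiv:2102.10690.

[La] V. Lafforgue: *Chtoucas pour les groupes réductifs et paramétrisation de Langlands globale*, J. AMS **31** (2018).

[Le] S. Y. Lee: *Eichler–Shimura relations for Shimura varieties of Hodge type*, arXiv:2006.11745.

[Li] H. Li: *Congruence relations of GSpin Shimura varieties*, arXiv:1812.11261.

[LZ] Q. Lu, W. Zheng: *Categorical traces and a relative Lefschetz–Verdier formula*, Forum Math. Sigma **10** (2022).

[Mo] B. Moonen: *Serre–Tate theory for moduli spaces of PEL type*, arXiv:math/0203288.

[MY] K. Madapusi, A. Youcis: *On canonicity for integral models of Shimura varieties with hyperspecial level*, arXiv:2604.06442.

[PR] G. Pappas, M. Rapoport: *p-adic shtukas and Shimura varieties*, arXiv:2106.08270.

[Sch] P. Scholze: *Étale cohomology of diamonds*, arXiv:1709.07343.

[SGA4] M. Artin, A. Grothendieck, J.-L. Verdier: *Théorie des topos et cohomologie étale des schémas*, vol. 3, Lecture Notes in Math. **305** (1973).

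[Va] Y. Varshavsky: *Lefschetz–Verdier trace formula and a generalization of a theorem of Fujiwara*, Geom. Funct. Anal. **17** (2007).

[We] T. Wedhorn: *Congruence relations on some Shimura varieties*, J. reine angew. Math. **524** (2000).

[Wu] Z. Wu: *$S=T$ for Shimura varieties and moduli spaces of p-adic shtukas*, arXiv:2110.10350.

[XZ] L. Xiao, X. Zhu: *Cycles on Shimura varieties via geometric Satake*, arXiv:1707.05700.

[Zh1] X. Zhu: *Affine Grassmannians and the geometric Satake in mixed characteristic*, Ann. of Math. **185** (2017).

[Zh2] X. Zhu: *Tame categorical local Langlands correspondence*, arXiv:2504.07482.
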